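\documentclass[reqno]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Max}{\operatorname{Max}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{On the noncommutative Ionescu-Wainger multiplier theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Ionescu-Wainger multiplier theorem is extended to functions with values in a noncommutative $L^p$-space, $1<p<\infty$. For the fractions of denominator at most $N$ the constant is $\exp(C\log N/\log\log N)$, and this order is optimal already for scalar functions. As a consequence, the ergodic Hilbert transform and the ergodic averages along polynomial orbits satisfy a maximal inequality and converge bilaterally almost uniformly in all these spaces.
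\end{abstract}

\section{Introduction}

Throughout, $\M$ is a von Neumann algebra with a normal semifinite faithful trace $\tau$, and $L^p(\M)$ is the associated $L^p$-space. We write $e(t)=\exp(2\pi{\rm i}t)$ and denote by $T_m$ the Fourier multiplier with symbol $m$, on $\R^d$ or on $\Z^d$. The denominator $q(\alpha)$ of $\alpha\in{\mathbb Q}^d$ is the least integer $q\ge1$ with $q\alpha\in\Z^d$. A symbol $m$ supported in a small cube about the origin of $\R^d$ gives rise to the periodic symbol
\[
 m_N(\xi)=\sum_{q(\alpha)\le N}m(\xi-\alpha).
\]
The Ionescu-Wainger theorem says that, if the side of the cube is at most a suitable negative power of $N$, then for $1<p<\infty$ and $\eta>0$
\begin{equation}\label{IW}
 \|T_{m_N}\|_{\ell^p(\Z^d)\to\ell^p(\Z^d)}
 \le c_{p,d,\eta}\,N^\eta\,\|T_m\|_{L^p(\R^d)\to L^p(\R^d)}.
\end{equation}
Ionescu and Wainger \cite{IW} proved such an estimate for a larger, specially designed set of fractions, and used it to bound the discrete singular Radon transforms on $\ell^p$. Their theorem was refined, and extended to Hilbert space valued functions, in \cite{MSZ,Tao}. The form \eqref{IW} is due to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}.

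Our subject is the same estimate for functions with values in $L^p(\M)$. For fractions with one common denominator, the sampling principle of Magyar, Stein and Wainger \cite{MSW} works in any Banach space. To cover all denominators up to $N$, however, it needs a cube of exponentially small side. The known proofs of \eqref{IW} use square functions indexed by several primes at once. They rely on the equivalence of multiple Rademacher sums with independent ones, that is, on Pisier's $\alpha$-property, which the Schatten classes $S^p$, $p\ne2$, do not have.

We prove in Theorem~\ref{main} that \eqref{IW} holds for $L^p(\M)$-valued functions, with $c_{p,d,\eta}N^\eta$ replaced by
\begin{equation}\label{const}
 \exp\Big(C\,\frac{\log N}{\log\log N}\Big).
\end{equation}
This also improves the scalar constant of \cite{KMPWW}, which has a further factor $\log\log\log N$ in the exponent. We show that \eqref{const} is optimal up to the value of $C$ for every $p\neq2$. In particular, it cannot be replaced by a power of $\log N$.

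We then turn to ergodic theory. Let $\sigma_1,\dots,\sigma_l$ be commuting trace preserving automorphisms of $\M$, let $P_1,\dots,P_l\in\Z[t]$, and put $\sigma(n)=\sigma_1^{P_1(n)}\cdots\sigma_l^{P_l(n)}$. Consider
\begin{equation}\label{AH}
 A_Nx=\frac1N\sum_{n=1}^N\sigma(n)x,\qquad
 H_Nx=\sum_{0<|n|\le N}\frac{\sigma(n)x}{n}.
\end{equation}
For commutative $\M$, the pointwise convergence of $A_Nx$ is Bourgain's theorem \cite{Bo89}, and $H_N$ is treated in \cite{IW,MST,MSZ}. For general $\M$, Junge and Xu \cite{JX07} settled the case of linear averages. The closest nonlinear result known to us is the maximal inequality of Chen, Hong and Wang \cite{CHW} for averages along the powers $n^t$, in the range $p>(1+\sqrt5)/2$. We know of no earlier bound for $H_N$ with nonlinear polynomials in the whole range of $p$. In Theorem~\ref{ergodic} we obtain the maximal inequality and pointwise convergence for both sequences in \eqref{AH}, for all polynomials and all $1<p<\infty$.

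The main idea has a parallel in the work of Potapov, Sukochev and Xu \cite{PSX} on Rubio de Francia's inequality. They dispense with the $\alpha$-property by arranging that every frequency \emph{splits} into a sum of terms, each depending on one index only. The modulations then act on the indices separately, and an $L^\infty$ estimate can be combined with interpolation. We cut the set of fractions into pieces with such a splitting. On each piece the mixed row-column norms, which are the obstacle in $L^p(\M)$, turn out to be norms of compressions of a multiplication operator. Passing through a product of $\R^d$ with a compact group follows Tao \cite{Tao}, and the colouring of primes goes back to \cite{IW}.

We use some standard facts, for which see \cite{Bo86,HNVW,PX}. For $1<p<\infty$, the space $L^p(\M)$ is UMD with a constant depending only on $p$. For functions with values in a UMD space, the one-dimensional Littlewood-Paley inequality holds, and both the Riesz projections and any monotone family of conditional expectations are $R$-bounded. Here a family $(T_j)$ is $R$-bounded if $\E\|\sum\e_jT_jf_j\|\lesssim\E\|\sum\e_jf_j\|$, where $(\e_j)$ is a Rademacher sequence. The spaces $L^p(\M)$ form a complex interpolation scale, and $L^p(\Omega;L^p(\M))$ is again a noncommutative $L^p$-space. No constant below depends on $\M$.

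\section{Decomposition into boxes}\label{sec:boxes}

Fix a real number $N\ge16$ and let $Q=\lfloor N\rfloor!$. The group $G=(\Z/Q\Z)^d$ carries its uniform probability measure. Its dual $\Gamma=(Q^{-1}\Z/\Z)^d$ contains the set $\Sigma_N$ of all fractions of denominator at most $N$, taken modulo $\Z^d$. By the Chinese remainder theorem,
\[
 G=\prod_\ell G_\ell,\qquad \Gamma=\bigoplus_\ell\Gamma_\ell,
\]
where $\ell$ runs over the primes up to $N$ and $\Gamma_\ell$ consists of the elements whose denominator is a power of $\ell$. Let $K$ be the largest number of distinct prime factors of an integer not exceeding $N$. Since $K!\le N$, we have $K\lesssim\log N/\log\log N$. Put $L=N^{1/K}$.

Let $1\le k\le K$. Take a partition $\cP_1,\dots,\cP_k$ of the primes up to $N$, and integers $n_i\ge0$ with $n_1+\dots+n_k\le K$. The corresponding \emph{box} is the set
\[
 \Lambda=\Lambda_1+\dots+\Lambda_k,\qquad
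 \Lambda_i=\Big\{\beta\in\bigcup_{\ell\in\cP_i}\Gamma_\ell\setminus\{0\}:\
 L^{n_i}\le q(\beta)<L^{n_i+1}\Big\}.
\]
We also regard $\{0\}$ as a box, with $k=0$. Each $\alpha\in\Lambda$ splits uniquely as $\alpha_1+\dots+\alpha_k$, and the $\alpha_i$ range over the sets $\Lambda_i$ independently of one another. Moreover,
\begin{equation}\label{denom}
 q(\alpha)=\prod_iq(\alpha_i)\le\prod_iL^{n_i+1}\le N^2.
\end{equation}

\begin{lem}\label{cover}
There are weights $b_\Lambda\ge0$, indexed by the boxes, such that $\sum b_\Lambda\le C^K$ and $\sum b_\Lambda1_\Lambda=1$ on $\Sigma_N$.
\end{lem}

\begin{proof}
Fix $k\ge1$ and put each prime into one of $\cP_1,\dots,\cP_k$, independently and uniformly. An element $\alpha\in\Sigma_N$ belongs to a box of this partition if and only if $q(\alpha)$ has exactly one prime factor in each class. Indeed, the $n_i$ are then determined by $\alpha$, and $L^{n_1+\dots+n_k}\le q(\alpha)\le L^K$. This event has probability $k!/k^k\ge e^{-k}$ if $q(\alpha)$ has $k$ distinct prime factors, and probability zero otherwise. There are $\binom{K+k}{k}\le4^K$ choices of $(n_i)$. We sum over these choices, average over the partition, multiply by $k^k/k!$ and sum over $k$. Finally we add the box $\{0\}$ with weight one.
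\end{proof}

\begin{lem}\label{projection}
Let $1<p<\infty$. The multiplier $\Theta$ with symbol $1_{\Sigma_N}$ has norm at most $C_p^K\log N$ on $L^p(G;L^p(\M))$.
\end{lem}

\begin{proof}
Let $\cP$ be a set of primes up to $N$, and let $u$ be a function on the integers with $|u|\le1$. Consider the multiplier on $\prod_{\ell\in\cP}G_\ell$ whose symbol is $u(q(\beta))$ on $\bigcup_{\ell\in\cP}\Gamma_\ell\setminus\{0\}$ and zero elsewhere. We claim that its norm is at most $C_p$.

Let $d_\ell F$ be the part of $F$ carried by the frequencies whose denominator has largest prime factor $\ell$. Let $E_\ell$ integrate out the variables in $G_{\ell'}$, $\ell'<\ell$. Then $E_\ell d_\ell F$ is the part of $F$ carried by $\Gamma_\ell\setminus\{0\}$. Both $(d_\ell F)$ and $(E_\ell d_\ell F)$ are martingale difference sequences, and $(E_\ell)$ is $R$-bounded. Hence
\[
 \Big\|\sum_\ell E_\ell d_\ell F\Big\|_p\lesssim
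 \E\Big\|\sum_\ell\e_\ell E_\ell d_\ell F\Big\|_p\lesssim
 \E\Big\|\sum_\ell\e_\ell d_\ell F\Big\|_p\lesssim\|F\|_p.
\]
Now split $E_\ell d_\ell F$ according to the exact denominator $\ell^a$. In the lexicographic order of the pairs $(\ell,a)$ the pieces are again martingale differences. They may therefore be multiplied by $u(\ell^a)$, and the claim follows.

For a box $\Lambda$ and $t\in\R$, the splitting shows that $q(\alpha)^{{\rm i}t}1_\Lambda(\alpha)$ is a product of $k$ symbols as in the claim, acting on separate variables. By Fubini's theorem its multiplier norm is at most $C_p^k$.

Let $\vartheta$ be the even continuous function on $\R$ which equals $1$ on $[0,\log\lfloor N\rfloor]$, vanishes beyond $\log(\lfloor N\rfloor+1)$ and is linear in between. We have $|\hat\vartheta(t)|\lesssim\min(\log N,|t|^{-1},Nt^{-2})$, so that $\|\hat\vartheta\|_1\lesssim\log N$. By Lemma~\ref{cover},
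\[
 1_{\Sigma_N}(\alpha)=\sum_\Lambda b_\Lambda\int_\R
 q(\alpha)^{2\pi{\rm i}t}\,1_\Lambda(\alpha)\,\hat\vartheta(t)\,dt,
 \qquad\alpha\in\Gamma,
\]
and the assertion follows.
\end{proof}

\section{The multiplier theorem}\label{sec:multiplier}

\begin{thm}\label{main}
Let $r\ge2$ be an integer, $(2r)'\le p\le2r$, $N\ge16$ and $h=N^{-4r}$. Let $m$ be a bounded symbol supported in $[-h,h]^d$.
\begin{enumerate}[\rm i)]
\item For $X=L^p(\M)$ we have
\[
 \|T_{m_N}\|_{B(\ell^p(\Z^d;X))}\le
 \exp\Big(C_{r,d}\frac{\log N}{\log\log N}\Big)\,\|T_m\|_{B(L^p(\R^d;X))}.
\]
\item If $p\ne2$, $m$ is smooth, $m(0)=1$ and $N\ge N_0(p)$, then
\[
 \|T_{m_N}\|_{B(\ell^p(\Z^d))}\ge\exp\Big(c_p\frac{\log N}{\log\log N}\Big),
 \qquad c_p>0.
\]
\end{enumerate}
\end{thm}

The following inequality takes the place of the scalar square function estimates.

\begin{rk}\label{rosenthal}
Let $2\le p<\infty$, let $\cN$ be semifinite, and let $(g_\ell)$ be finitely many independent mean zero random variables with values in $L^p(\cN)$. The noncommutative Rosenthal inequality of Junge and Xu \cite{JX03,JX08} states that $(\E\|\sum g_\ell\|_p^p)^{1/p}$ is at most $C_p$ times the largest of
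\[
 \Big(\sum_\ell\E\|g_\ell\|_p^p\Big)^{1/p},\qquad
 \Big\|\Big(\sum_\ell\E\,g_\ell^*g_\ell\Big)^{1/2}\Big\|_p,\qquad
 \Big\|\Big(\sum_\ell\E\,g_\ell g_\ell^*\Big)^{1/2}\Big\|_p.
\]
\end{rk}

Fix a real even Schwartz function $\varphi$ with $1_{[-1,1]^d}\le\hat\varphi\le1_{[-2,2]^d}$, and a Schwartz function $\omega\ge|\varphi|$ with spectrum in $[-1,1]^d$. To obtain $\omega$, take a nonnegative Schwartz function with this spectrum which is at least $1$ on the unit cube, and sum its integer translates with suitable rapidly decreasing coefficients. Write $\varphi_h(x)=h^d\varphi(hx)$, and likewise $\omega_h$.

We shall twice use the following case of Poisson's formula. If $g$ is a Schwartz function with spectrum in $[-a,a]^d$, $\gamma\in\Gamma$ and $a\,q(\gamma)<1$, then
\begin{equation}\label{poisson}
 \sum_{n\in\Z^d}g(n)e(\gamma\cdot n)=1_{\{\gamma=0\}}\int_{\R^d}g.
\end{equation}

For a function $f$ on $\Z^d$ and a set $\Lambda\subset\Gamma$ define, for $x\in\R^d$ and $y\in G$,
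\[
 f_\alpha(x)=\sum_{n\in\Z^d}\varphi_h(x-n)e(-\alpha\cdot n)f(n),\qquad
 R_\Lambda f(x,y)=\sum_{\alpha\in\Lambda}e(\alpha\cdot y)f_\alpha(x).
\]
Then $\hat f_\alpha(\theta)=\hat\varphi(\theta/h)\hat f(\alpha+\theta)$. If $\Lambda$ is a box or $\Lambda=\Sigma_N$, its points are $N^{-4}$-separated by \eqref{denom}. As $4h<N^{-4}$, Plancherel's theorem gives
\begin{equation}\label{L2}
 \|R_\Lambda f\|_2^2=\sum_{\alpha\in\Lambda}\|f_\alpha\|_2^2\le\|f\|_2^2.
\end{equation}

\begin{lem}\label{box}
For every box $\Lambda$ and $2\le p<\infty$,
\[
 \|R_\Lambda f\|_{L^p(\R^d\times G;L^p(\M))}\le C_{p,d}^K\,\|f\|_{\ell^p(\Z^d;L^p(\M))}.
\]
\end{lem}

\begin{proof}
As a function of the variables $(y_\ell)_{\ell\in\cP_1}$, $R_\Lambda f$ is the sum of the independent mean zero variables
\[
 g_\ell=\sum_{\beta\in\Lambda_1\cap\Gamma_\ell}e(\beta\cdot y)z_\beta,
 \qquad\ell\in\cP_1,
\]
where $x$ and the remaining coordinates of $y$ are absorbed into the algebra. Apply Remark~\ref{rosenthal}. The first quantity there is the $L^p$-norm of $(\ell,y)\mapsto g_\ell(y)$, with counting measure in $\ell$. By Parseval's identity, the other two are the $L^p$-norms of the column and of the row with entries $z_\beta$, $\beta\in\Lambda_1$. All three are norms in noncommutative $L^p$-spaces, so the argument can be repeated for $\cP_2,\dots,\cP_k$. The outcome is
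\[
 \|R_\Lambda f\|_p\le C_p^k\max_{D,U,V}\|W_{D,U,V}f\|_p,
\]
the maximum being over the partitions of $\{1,\dots,k\}$ into three sets. Here $Wf=W_{D,U,V}f$ is the matrix valued function
\[
 Wf(x,B,y)=\Big[\sum_{\delta\in\Lambda_B}e(\delta\cdot y)
 f_{\delta+\beta+\gamma}(x)\Big]_{\beta\in\Lambda_U,\ \gamma\in\Lambda_V},
\]
the variable $B=(\ell_i)_{i\in D}$ runs over $\prod_{i\in D}\cP_i$ with counting measure, and
\[
 \Lambda_B=\sum_{i\in D}(\Lambda_i\cap\Gamma_{\ell_i}),\qquad
 \Lambda_U=\sum_{i\in U}\Lambda_i,\qquad\Lambda_V=\sum_{i\in V}\Lambda_i.
\]
Matrices carry the usual trace, and an empty sum of sets is $\{0\}$. We have $\|Wf\|_2^2=\sum_{\alpha\in\Lambda}\|f_\alpha\|_2^2\le\|f\|_2^2$. By interpolation it is enough to prove that
\begin{equation}\label{Linfty}
 \|Wf\|_\infty\le2^k\|\omega\|_1\|f\|_\infty.
\end{equation}

Fix $x$, $B$ and $y$. The set $\Lambda_i\cap\Gamma_{\ell_i}$ is the difference of two nested subgroups of $\Gamma_{\ell_i}$ whose elements have denominators less than $L^{n_i+1}$. The sums $\rho_i'$ and $\rho_i''$ of the characters in these subgroups are nonnegative and have mean one. Thus
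\[
 \kappa(n):=\sum_{\delta\in\Lambda_B}e(\delta\cdot n)=\prod_{i\in D}(\rho_i'-\rho_i'')(n),
 \qquad|\kappa|\le\rho:=\prod_{i\in D}(\rho_i'+\rho_i''),
\]
and $\rho$ has mean $2^{|D|}$. Put $w(n)=\omega_h(x-n)\rho(y-n)$.

Let $\delta$ be a frequency of $\rho$ and let $\beta,\beta'\in\Lambda_U$. As in \eqref{denom}, $q(\beta-\beta'-\delta)\le N^4$. Since $\delta$ and $\beta-\beta'$ involve different primes, $\beta-\beta'-\delta$ vanishes only when $\delta=0$ and $\beta=\beta'$. It follows from \eqref{poisson} that the functions $e(\beta\cdot n)$, $\beta\in\Lambda_U$, are orthogonal in $\ell^2(\Z^d,w)$, with squared norm $2^{|D|}\|\omega\|_1$. The same holds for $\Lambda_V$.

Because the frequencies split, the $(\beta,\gamma)$ entry of $Wf(x,B,y)$ is
\[
 \sum_n\varphi_h(x-n)\kappa(y-n)\;e(-\beta\cdot n)\,f(n)\,e(-\gamma\cdot n).
\]
Hence, for vectors $a=(a_\gamma)$ and $b=(b_\beta)$ with entries in the Hilbert space on which $\M$ acts,
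\begin{align*}
 |\langle Wf(x,B,y)a,b\rangle|
 &\le\|f\|_\infty\sum_nw(n)\Big\|\sum_\gamma e(-\gamma\cdot n)a_\gamma\Big\|\,
 \Big\|\sum_\beta e(\beta\cdot n)b_\beta\Big\|\\
 &\le2^{|D|}\|\omega\|_1\|f\|_\infty\|a\|\,\|b\|.
\end{align*}
This is \eqref{Linfty}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
i) Let $R=R_{\Sigma_N}$. Its adjoint is given by
\[
 R^*F(n)=H(n,n\bmod Q),\qquad H=\varphi_h*\Theta F,
\]
where the convolution acts on $x$ and $\Theta$ on $y$. Since $\hat\varphi(\theta/h)=1$ on the support of $m$,
\[
 R^*T_mRf(n)=\sum_{\alpha\in\Sigma_N}\int m(\theta)\hat f(\alpha+\theta)
 e((\alpha+\theta)\cdot n)\,d\theta=T_{m_N}f(n).
\]
It therefore suffices to bound $R$ and $R^*$ on $L^p$ by $C_{r,d}^K\log N$. Both are contractions on $L^2$ by \eqref{L2}. By interpolation and duality we may assume that $p=2r$.

Lemma~\ref{cover} gives $R=\Theta\sum b_\Lambda R_\Lambda$, so the bound for $R$ follows from Lemmas~\ref{projection} and~\ref{box}.

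For $R^*$ we may take $F$ smooth and compactly supported, with values in a finite-dimensional subspace of $L^1(\M)\cap\M$. Expanding the power, we get
\[
 \tau\big((H^*H)^r\big)(x,y)=\sum_\gamma g_\gamma(x)e(\gamma\cdot y),
\]
where $q(\gamma)\le N^{2r}$ and each $g_\gamma$ is a Schwartz function with spectrum in the cube $[-4rh,4rh]^d$. As $4rhN^{2r}<1$, formula \eqref{poisson} yields
\[
 \|R^*F\|_{2r}^{2r}=\int g_0=\|H\|_{2r}^{2r}.
\]
Finally $\|H\|_{2r}\le\|\varphi\|_1\|\Theta F\|_{2r}$, and Lemma~\ref{projection} applies.

ii) By duality let $p<2$. Put $k_0=\lfloor\log N/(3\log\log N)\rfloor$, so that $N^{1/k_0}\ge\log^3N$. By Chebyshev's estimates, the interval $(N^{1/(2k_0)},N^{1/k_0}]$ contains at least $4k_0^2$ primes when $N$ is large. Hence for some $k\in[k_0,2k_0)$ there are $2k$ primes $\ell_1,\dots,\ell_{2k}$ in $(N^{1/(k+1)},N^{1/k}]$. A product of distinct ones among them is at most $N$ exactly when it has at most $k$ factors. Their full product $q_0$ is at most $N^2$.

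Let $M$ be the norm of $T_{m_N}$. This operator has a summable kernel. Testing it on $q_0$-periodic functions of $n_1$, truncated to large cubes, we see that the symbol $m_N(a/q_0,0,\dots,0)$ has multiplier norm at most $M$ on $L^p(\Z/q_0\Z)$. Since $h<N^{-3}$, this multiplier is the projection onto the characters of $\prod_{i\le2k}\Z/\ell_i\Z$ with at most $k$ nontrivial components.

Let $0\le j\le k$, and fix a character of the last $k$ factors with exactly $k-j$ nontrivial components. Restricting to its multiples by functions of the first $k$ factors, we find that the projection $S_j$ onto the characters of $\prod_{i\le k}\Z/\ell_i\Z$ with at most $j$ nontrivial components has norm at most $M$. Let $\E_i$ be the mean over $\Z/\ell_i\Z$, and let $S_{-1}=0$. Then
\[
 \prod_{i\le k}\|2\E_i-I\|\le\Big\|\bigotimes_{i\le k}(2\E_i-I)\Big\|
 =\Big\|\sum_{j=0}^k(-1)^j(S_j-S_{j-1})\Big\|\le(2k+1)M.
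\]
If $g$ is the indicator of a set of measure $a<1/2$, then
\[
 \|(2\E_i-I)g\|_p^p\big/\|g\|_p^p=(1-2a)^p+2^p(1-a)a^{p-1}.
\]
As $p<2$, this exceeds $1$ for all small $a>0$. Thus $\|2\E_i-I\|\ge1+c_p$ once $\ell_i$ is large, and $M\ge(1+c_p)^k/(2k+1)$.
\end{proof}

\section{Ergodic theorems along polynomial orbits}\label{sec:ergodic}

A sequence $(x_N)$ converges to $x_\infty$ \emph{bilaterally almost uniformly} (b.a.u.) if for every $\eta>0$ there is a projection $v\in\M$ with $\tau(1-v)<\eta$ and $\|v(x_N-x_\infty)v\|_\infty\to0$. For a family $(x_m)$ of self-adjoint elements of $L^p(\M)$ we put
\[
 \Max_p(x_m)=\inf\{\|a\|_p:\ -a\le x_m\le a\ \text{ for all }m\}.
\]
This quantity is subadditive. For $1<p<\infty$ it is the supremum of its values on finite subfamilies, by weak compactness.

\begin{thm}\label{ergodic}
Let $1<p<\infty$ and let $A_N$, $H_N$ be as in \eqref{AH}. For self-adjoint $x\in L^p(\M)$,
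\[
 \Max_p(A_Nx)+\Max_p(H_Nx)\le C\|x\|_p,
\]
where $C$ depends only on $p$ and on the largest degree of the polynomials. For every $x\in L^p(\M)$, the sequences $(A_Nx)$ and $(H_Nx)$ converge in norm and b.a.u.
\end{thm}

We first collect three facts about $\Max_p$. They are known in substance (see \cite{JX07,HWW}), and we include the short proofs. Call a self-adjoint sequence $(x_m)$ \emph{regular} if
\[
 \Max_p(x_m-x_{m'}:\ m,m'\ge M)\to0\quad\text{as }M\to\infty.
\]
For a trace preserving action $\pi$ of $\Z^d$ on $\M$ and $k\in\ell^1(\Z^d)$, write $k(\pi)=\sum_nk(n)\pi^n$.

\begin{lem}\label{max}
Let $1<p<\infty$.
\begin{enumerate}[\rm i)]
\item $\Max_p(x_m)\le C_p\,\E\|\sum\e_mx_m\|_p$ for finite self-adjoint families.
\item Let $k_m\in\ell^1(\Z^d)$ be real. If $\Max_p(k_m*f)\le B\|f\|_p$ for all self-adjoint $f\in\ell^p(\Z^d;L^p(\M))$, then $\Max_p(k_m(\pi)x)\le B\|x\|_p$ for all self-adjoint $x\in L^p(\M)$.
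\item A regular sequence converges in norm and b.a.u.
\end{enumerate}
\end{lem}

\begin{proof}
i) We use the noncommutative Khintchine inequality \cite{LPP}. For $p\ge2$ it says that $\E\|\sum\e_mx_m\|_p$ is equivalent to the larger of the norms of $(\sum|x_m|^2)^{1/2}$ and $(\sum|x_m^*|^2)^{1/2}$. We may then take $a=(\sum x_m^2)^{1/2}$.

For $p<2$ it provides a decomposition $x_m=w_m+w_m^*$ such that $b=(\sum w_m^*w_m)^{1/2}$ satisfies $\|b\|_p\lesssim\E\|\sum\e_mx_m\|_p$. Write $w_m=u_mb$ with $\sum u_m^*u_m\le1$, and put $a_m=u_mbu_m^*$. From $(u_m\pm1)b(u_m\pm1)^*\ge0$ we get $\pm x_m\le b+a_m$. By Jensen's inequality, $\sum\tau(a_m^p)\le\sum\tau(u_mb^pu_m^*)\le\tau(b^p)$. Since $t^{1/p}$ is operator monotone, $a=b+(\sum a_m^p)^{1/p}$ is a suitable majorant.

ii) We may assume that there are finitely many $k_m$, all of finite support. Let $f(n)=\pi^{-n}x$ on a large cube and $f=0$ elsewhere. Then $k_m*f(n)=\pi^{-n}k_m(\pi)x$ on a cube of almost the same volume. If $a$ majorises the family $(\pm k_m*f)$, then $\pi^na(n)$ majorises $(\pm k_m(\pi)x)$ for every $n$ in the smaller cube. Choose the $n$ which minimises $\|a(n)\|_p$ and let the cube grow.

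iii) The relation $-a\le x\le a$ implies $\|x\|_p\le\|a\|_p$, so the sequence has a norm limit $x_\infty$. Choose $M_k$ and $a_k$ with $\|a_k\|_p\le4^{-k}$ and $\pm(x_m-x_\infty)\le a_k$ for $m\ge M_k$. For large $k_0$, the projection $v=\bigwedge_{k\ge k_0}1_{[0,2^{-k}]}(a_k)$ has the required properties.
\end{proof}

The proof of Theorem~\ref{ergodic} occupies the rest of the section. The treatment of small and large scales follows the commutative scheme of \cite{MST,MSZ}. The iteration in $p$ is that of Nagel, Stein and Wainger \cite{NSW}, which was used for noncommutative maximal inequalities in \cite{HWW}.

\paragraph{The measures $\mu_j$.}
Let $d\ge1$ bound the degrees of the polynomials and put $P(n)=(n,n^2,\dots,n^d)$. Grouping the monomials, we write $\sigma(n)=\pi^{P(n)}\sigma(0)$ for a trace preserving action $\pi$ of $\Z^d$. Replacing $x$ by $\sigma(0)x$, we assume that $\sigma(n)=\pi^{P(n)}$.

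Fix $1<\lambda\le2$. Let $K_j$, $j\ge1$, be real functions on $\R$ with
\begin{equation}\label{adm}
 \operatorname{supp}K_j\subset[-\lambda^j,\lambda^j],\qquad
 \operatorname{Var}K_j\lesssim\lambda^{-j},\qquad\int K_j=0,
\end{equation}
and define measures on $\Z^d$ by
\[
 \mu_j=\sum_{n\in\Z}K_j(n)\delta_{P(n)},\qquad
 \nu_T=\frac1T\sum_{|n|\le T}\delta_{P(n)}\quad(T\ge1).
\]
Note that $|\mu_j|\lesssim\nu_{\lambda^j}$. Implicit constants may now depend on $d$, $\lambda$, the exponents and the constant in \eqref{adm}. We use the same letter for a convolution operator, its kernel and its symbol, except that the symbol of $\mu_j$ is written $\hat\mu_j$.

\paragraph{The cut-offs $\Pi_{j,s}$.}
Take a smooth even function $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-\lambda,\lambda]}$, and put $\chi_j(\theta)=\prod_{i=1}^d\chi(\lambda^{ji}\theta_i)$. Then $\chi_j=1$ on the support of $\chi_{j+1}$.

Fix an integer $r\ge2$. For $s\ge0$ let $N_s=16\lambda^s$ and $J_s=\kappa_0(s+1)$, where the integer $\kappa_0\ge2$ is so large that $\lambda^{1+s-j}\le N_s^{-4r}$ whenever $j>J_s$. Define
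\[
 \Pi_{j,s}(\xi)=
 \begin{cases}
 1,&j\le J_s,\\
 \sum_{q(\alpha)\le N_s}(\chi_{j-s}-\chi_{j+s})(\xi-\alpha),&j>J_s.
 \end{cases}
\]
The summands have disjoint supports. Therefore $0\le\Pi_{j,s}\le1$ and $\Pi_{j,s+1}\Pi_{j,s}=\Pi_{j,s}$. The kernels of these operators are real, even and summable. With $\Pi_{j,-1}=0$, put $\Delta_{j,s}=\Pi_{j,s}-\Pi_{j,s-1}$. Then
\begin{equation}\label{delta}
 \sum_{s\ge0}\Delta_{j,s}=1,\qquad
 \Delta_{j,s}=\Pi_{j,s}(1-\Pi_{j,s-1})=\Pi_{j,s+1}\Delta_{j,s},
\end{equation}
the sum being finite for each $j$. In what follows $(c_j)$ is any finitely supported sequence with $|c_j|\le1$.

\begin{lem}\label{LP}
If $(2r)'\le p\le2r$ and $\eta>0$, then $\sum_jc_j\Pi_{j,s}$ has norm at most $C_\eta\lambda^{\eta s}$ on $\ell^p(\Z^d;L^p(\M))$.
\end{lem}

\begin{proof}
The terms with $j\le J_s$ contribute at most $J_s$. The others add up to $m_{N_s}$, where $m$ has the support required in Theorem~\ref{main} and is of the form $\sum_jb_j(\chi_j-\chi_{j+1})$ with $|b_j|\le2s$. By that theorem it is enough to show that $\|T_m\|\lesssim s$.

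Changing one factor at a time, we write
\[
 (\chi_j-\chi_{j+1})(\theta)=\sum_{i=1}^d\psi_i(\lambda^{ji}\theta_i)B_{j,i}(\theta),
\]
where $\psi_i\in C_c^\infty(\R\setminus\{0\})$ and $B_{j,i}$ is a product of dilates of $\chi$ in the other variables. Each such dilate is an integral of Riesz projections with bounded total mass, so the $B_{j,i}$ are $R$-bounded. Fix $i$ and choose $\tilde\psi\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ on the support of $\psi_i$. Insert the factor $\tilde\psi(\lambda^{ji}\theta_i)$ in the $j$-th term and move it to the dual function. Randomisation and the Littlewood-Paley inequality in the $i$-th variable, applied in $L^p$ and in $L^{p'}$, give the bound.
\end{proof}

\paragraph{The $L^2$ estimate.}
We need Weyl's inequality in the following form (see \cite[Proposition~4.3]{GT} and \cite[\S1.1]{TaoBook}). There is $c=c(d)\in(0,1)$ such that for $T,Y\ge1$ and every interval $I\subset[-T,T]$,
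\begin{equation}\label{weyl}
 \Big|\sum_{n\in I}e(\xi\cdot P(n))\Big|\lesssim Y^{-c}\,T,
\end{equation}
unless there is a fraction $\alpha$ with $q(\alpha)\le Y$ and $|\xi_i-\alpha_i|\le YT^{-i}$ for all $i$.

\begin{lem}\label{decay}
We have $\sum_j|\hat\mu_j|\,\Delta_{j,s}\lesssim(s+1)\lambda^{-cs}$ everywhere.
\end{lem}

\begin{proof}
By telescoping, $\sum_j\Delta_{j,s}\le\sum_j\Pi_{j,s}\le J_s+2s$. In view of \eqref{delta} and $|\hat\mu_j|\lesssim1$, it suffices to show that $|\hat\mu_j(\xi)|\lesssim\lambda^{-cs}$ whenever $\Pi_{j,s}(\xi)\ne1$. In that case $j>J_s\ge2s$.

If \eqref{weyl} holds with $T=\lambda^j$ and $Y=\lambda^s$, summation by parts gives the result. Otherwise there is $\alpha$ with $q=q(\alpha)\le\lambda^s$ and $\chi_{j-s}(\xi-\alpha)=1$. Since $\Pi_{j,s}(\xi)\ne1$, we must have $\chi_{j+s}(\xi-\alpha)\ne0$. Thus $|(\xi-\alpha)\cdot P(n)|\lesssim\lambda^{-s}$ for $|n|\le\lambda^j$, and
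\[
 |\hat\mu_j(\xi)|\lesssim\lambda^{-s}+\sum_{b=1}^q\Big|\sum_{n\equiv b\ ({\rm mod}\ q)}K_j(n)\Big|.
\]
Each inner sum differs from $q^{-1}\int K_j=0$ by at most $\operatorname{Var}K_j$. The right-hand side is therefore $O(\lambda^{-s}+\lambda^{s-j})=O(\lambda^{-s})$.
\end{proof}

\paragraph{Maximal partial sums.}
Let $B_s(p)$ be the supremum, over all $(c_j)$, of the norm of $\sum_jc_j\mu_j\Delta_{j,s}$ on $\ell^p(\Z^d;L^p(\M))$. Put $U_{m,s}=\sum_{j\le m}\mu_j\Delta_{j,s}$.

\begin{lem}\label{partial}
For $1<p<\infty$ and self-adjoint $f$,
\[
 \Max_p(U_{m,s}f:\ m\ge1)\lesssim(s+1)B_s(p)\|f\|_p.
\]
\end{lem}

\begin{proof}
We may restrict $j$ and $m$ to a finite range. Let $Q=\lfloor N_s\rfloor!$, and let $j_0$ be the least integer $j_0\ge J_s$ with $\lambda^{j_0-s-1}\ge4Q$. Then $\log j_0\lesssim s+1$.

A partial sum with $m\le j_0$ is a sum of dyadic blocks of terms, with at most one block from each of $O(s+1)$ generations. The blocks of one generation are disjoint. By Lemma~\ref{max}~i), the value of $\Max_p$ on them is $O(B_s(p)\|f\|_p)$. This settles the terms with $j\le j_0$.

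For $j>j_0$ let
\[
 \Phi_j(\xi)=\sum_{\alpha\in Q^{-1}\Z^d}\chi_{j-s-1}(\xi-\alpha).
\]
The summands have disjoint supports. For $j'>j_0$, the product $\Phi_j\Delta_{j',s}$ equals $\Delta_{j',s}$ if $j'\ge j$, and vanishes if $j'\le j-2s-2$. Split the indices $j>j_0$ into residue classes modulo $2s+2$. If $g$ is the sum of $\mu_j\Delta_{j,s}f$ over one class, then $\|g\|_p\le B_s(p)\|f\|_p$, and the tails of this sum are the functions $\Phi_jg$. It remains to check that $\Max_p(\Phi_jg)\lesssim\|g\|_p$.

The kernel of $\Phi_j$ is a product of one-dimensional kernels. Each of them is dominated by a constant multiple of a convex combination of symmetric averages along $Q\Z$. The maximal ergodic theorem of Junge and Xu \cite[Theorem~4.1]{JX07} asserts that the ergodic averages of a trace preserving automorphism, applied to $u\ge0$, have a common majorant of norm at most $C_p\|u\|_p$. Starting from $u=|g|$, we apply it to the shifts by $\pm Q$ in each of the $d$ coordinates in turn.
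\end{proof}

\paragraph{The iteration in $p$.}
The next lemma contains the main estimate of the section.

\begin{lem}\label{iteration}
For every $1<p<\infty$ there are a choice of $r$ and a number $c_p>0$ such that $B_s(p)\lesssim\lambda^{-c_ps}$. Moreover, for self-adjoint $f$,
\begin{equation}\label{maximal}
 \Max_p\Big(\sum_{j\le m}\mu_j*f:\ m\ge1\Big)+\Max_p(\nu_T*f:\ T\ge1)\lesssim\|f\|_p.
\end{equation}
\end{lem}

\begin{proof}
Call $p$ \emph{good} if the first assertion holds for all $\lambda$ and all families \eqref{adm}. By Lemma~\ref{decay}, the exponent $2$ is good. Transposition and reflection show that $B_s(p)=B_s(p')$.

Let $p$ be good. Lemma~\ref{partial} and \eqref{delta} bound the first term of \eqref{maximal}. Taking $\lambda=2$ and
\[
 K_j=2^{-j}1_{[-2^j,2^j]}-2^{1-j}1_{[-2^{j-1},2^{j-1}]},
\]
we bound the second term along the powers of two, and then for all $T$ by positivity. Put $t=p'$. After a reflection, duality gives
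\begin{equation}\label{dual}
 \Big\|\sum_j\nu_{T_j}*u_j\Big\|_t\lesssim\Big\|\sum_ju_j\Big\|_t,
 \qquad u_j\ge0,\quad T_j\ge1.
\end{equation}

Now consider an arbitrary family \eqref{adm}. The operator Cauchy-Schwarz inequality gives $|\mu_j*f_j|^2\lesssim\nu_{\lambda^j}*|f_j|^2$, and the same holds for the adjoints. By \eqref{dual} and the Khintchine inequality, the operators $\mu_j$ are $R$-bounded on $L^{2t}$. Choose $r\ge\max(t,2)$. Using \eqref{delta} and Lemma~\ref{LP}, we obtain
\begin{align*}
 \Big|\Big\langle\sum_jc_j\mu_j\Delta_{j,s}f,g\Big\rangle\Big|
 &=\Big|\E\Big\langle\sum_j\e_jc_j\mu_j\Delta_{j,s}f,\ \sum_j\e_j\Pi_{j,s+1}g\Big\rangle\Big|\\
 &\le C_\eta\lambda^{2\eta s}\|f\|_{2t}\|g\|_{(2t)'}
\end{align*}
for every $\eta>0$. Interpolation with Lemma~\ref{decay} shows that all exponents in $[2,2t)$ are good, and so are their conjugates. Thus, if $t\ge2$ is good, so is $3t/2$, together with all exponents between $3t/2$ and its conjugate. Starting from $t=2$ we reach every $p$.
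\end{proof}

\paragraph{Convergence along lacunary times.}
We now pass to the action $\pi$.

\begin{lem}\label{lacunary}
For $1<p<\infty$ and self-adjoint $x\in L^p(\M)$, the sequence $\big(\sum_{j\le m}\mu_j(\pi)x\big)_m$ is regular.
\end{lem}

\begin{proof}
By Lemmas~\ref{max}~ii), \ref{partial} and~\ref{iteration},
\[
 \Max_p(U_{m,s}(\pi)x:\ m\ge1)\lesssim(s+1)\lambda^{-c_ps}\|x\|_p.
\]
It is therefore enough to prove that $(U_{m,s}(\pi)x)_m$ is regular for each fixed $s$ and for $x$ in a set with dense span. Let $Q=\lfloor N_s\rfloor!$. By the mean ergodic theorem, we may suppose that either $x$ is invariant under $Q\Z^d$, or $x=z-\pi^{v}z$ with $v\in Q\Z^d$.

In the first case $x$ is a finite sum of eigenvectors of $\pi$ with frequencies in $Q^{-1}\Z^d$. For large $j$ the symbol $\Delta_{j,s}$ vanishes on this set, so the sequence is eventually constant.

In the second case, note that for $j>J_s$ the kernel of $\Pi_{j,s}$ is a fixed $Q\Z^d$-periodic function multiplied by the inverse Fourier transform of $\chi_{j-s}-\chi_{j+s}$. It thus differs from its translate by $v$ by $O_{s,v}(\lambda^{-j})$ in $\ell^1$. The same is true of $\Pi_{j,s-1}$. Hence $\sum_j\|(\mu_j\Delta_{j,s})(\pi)x\|_p<\infty$, which implies regularity.
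\end{proof}

\paragraph{End of the proof of Theorem~\ref{ergodic}.}
We may assume that $x\ge0$. For real $T\ge1$ put
\[
 A_T^\pm=\frac1T\sum_{1\le n\le T}\sigma(\pm n)x,\qquad
 Y_T=\sum_{0<|n|\le T}\frac{\sigma(n)x}{n}.
\]
By \eqref{maximal} and Lemma~\ref{max}~ii), there is an element $a$ with $\|a\|_p\lesssim\|x\|_p$ and $0\le A_T^\pm\le a$ for all $T$. It does not depend on $\lambda$. The functions
\[
 K_j=\lambda^{-j}1_{\pm(0,\lambda^j]}-\lambda^{1-j}1_{\pm(0,\lambda^{j-1}]}
 \quad\text{and}\quad
 K_j(t)=t^{-1}1_{\{\lambda^{j-1}<|t|\le\lambda^j\}}
\]
satisfy \eqref{adm}. Consequently the sequences $(A^\pm_{\lambda^j})_j$ and $(Y_{\lambda^j})_j$ obey the maximal inequality and are regular.

For $\lambda^j\le T\le\lambda^{j+1}$ we have
\[
 -z_j\le Y_T-Y_{\lambda^j}\le z_j,\qquad
 -(\lambda-1)a\le A_T^+-A^+_{\lambda^j}\le z_j,
\]
where
\[
 z_j=\lambda^{-j}\sum_{\lambda^j<|n|\le\lambda^{j+1}}\sigma(n)x
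 \ \le\ 2(\lambda-1)a+\sum_\pm\big(A^\pm_{\lambda^{j+1}}-A^\pm_{\lambda^j}\big).
\]
The choice $\lambda=2$ gives the maximal inequality for $H_Nx=Y_N$. For general $\lambda$ we obtain
\[
 \limsup_{M\to\infty}\ \Max_p(Y_T-Y_{T'}:\ T,T'\ge M)\le4(\lambda-1)\|a\|_p,
\]
and the same estimate for $A_T^+$. Letting $\lambda\to1$, we conclude that $(A_Nx)$ and $(H_Nx)$ are regular. Lemma~\ref{max}~iii) completes the proof. \hfill$\Box$

\begin{rk}
Apply Theorem~\ref{ergodic} to the shift on $\ell^\infty(\Z)\,\bar\otimes\,\M$. It follows that for every $P\in\Z[t]$ and $1<p<\infty$ the discrete singular Radon transform
\[
 f\longmapsto\sum_{n\ne0}\frac{f(\cdot-P(n))}{n}
\]
is bounded on $\ell^p(\Z;L^p(\M))$, with a bound depending only on $p$ and $\deg P$. In particular, it is completely bounded on $\ell^p(\Z)$.
\end{rk}

\begin{thebibliography}{99}

\bibitem{Bo86} J.~Bourgain, \emph{Vector-valued singular integrals and the $H^1$-BMO duality}, Probability theory and harmonic analysis (Cleveland, 1983), Dekker, 1986, 1--19.

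\bibitem{Bo89} J.~Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES \textbf{69} (1989), 5--45.

\bibitem{CHW} C.~Chen, G.~Hong and L.~Wang, \emph{A noncommutative maximal inequality for ergodic averages along arithmetic sets}, preprint, 2024.

\bibitem{GT} B.~Green and T.~Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540.

\bibitem{HWW} G.~Hong, S.~Wang and X.~Wang, \emph{Pointwise convergence of noncommutative Fourier series}, Mem. Amer. Math. Soc. \textbf{302} (2024).

\bibitem{HNVW} T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis, \emph{Analysis in Banach spaces}, vols.~I and II, Springer, 2016 and 2017.

\bibitem{IW} A.~D.~Ionescu and S.~Wainger, \emph{$L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. \textbf{19} (2006), 357--383.

\bibitem{JX03} M.~Junge and Q.~Xu, \emph{Noncommutative Burkholder/Rosenthal inequalities}, Ann. Probab. \textbf{31} (2003), 948--995.

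\bibitem{JX07} M.~Junge and Q.~Xu, \emph{Noncommutative maximal ergodic theorems}, J. Amer. Math. Soc. \textbf{20} (2007), 385--439.

\bibitem{JX08} M.~Junge and Q.~Xu, \emph{Noncommutative Burkholder/Rosenthal inequalities II: applications}, Israel J. Math. \textbf{167} (2008), 227--282.

\bibitem{KMPWW} D.~Kosz, M.~Mirek, S.~Peluse, R.~Wan and J.~Wright, \emph{The multilinear circle method and a question of Bergelson}, preprint, 2024.

\bibitem{LPP} F.~Lust-Piquard and G.~Pisier, \emph{Non commutative Khintchine and Paley inequalities}, Ark. Mat. \textbf{29} (1991), 241--260.

\bibitem{MSW} A.~Magyar, E.~M.~Stein and S.~Wainger, \emph{Discrete analogues in harmonic analysis: spherical averages}, Ann. of Math. \textbf{155} (2002), 189--208.

\bibitem{MST} M.~Mirek, E.~M.~Stein and B.~Trojan, \emph{$\ell^p(\Z^d)$-estimates for discrete operators of Radon type: maximal functions and vector-valued estimates}, J. Funct. Anal. \textbf{277} (2019), 2471--2521.

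\bibitem{MSZ} M.~Mirek, E.~M.~Stein and P.~Zorin-Kranich, \emph{Jump inequalities for translation-invariant operators of Radon type on $\Z^d$}, Adv. Math. \textbf{365} (2020), 107065.

\bibitem{NSW} A.~Nagel, E.~M.~Stein and S.~Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. \textbf{75} (1978), 1060--1062.

\bibitem{PX} G.~Pisier and Q.~Xu, \emph{Non-commutative $L^p$-spaces}, Handbook of the geometry of Banach spaces, vol.~2, North-Holland, 2003, 1459--1517.

\bibitem{PSX} D.~Potapov, F.~Sukochev and Q.~Xu, \emph{On the vector-valued Littlewood-Paley-Rubio de Francia inequality}, Rev. Mat. Iberoam. \textbf{28} (2012), 839--856.

\bibitem{TaoBook} T.~Tao, \emph{Higher order Fourier analysis}, Amer. Math. Soc., 2012.

\bibitem{Tao} T.~Tao, \emph{The Ionescu-Wainger multiplier theorem and the adeles}, Mathematika \textbf{67} (2021), 647--677.

\end{thebibliography}

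\end{document}
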